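\documentclass[conference,a4paper]{IEEEtran}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\braket}[2]{\langle #1|#2\rangle}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\las}{las}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\sloppy

\title{Lov{\'a}sz's Theta Function, Sums of Squares\\ and the Zero-Error Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
Lov\'asz's bound to the capacity of a graph is the first level of the sum-of-squares (Lasserre) hierarchy, whose higher levels converge, at each block-length, to the size of the largest zero-error code. We prove that, for every graph and every fixed level, the resulting bound grows with the block-length at exactly Lov\'asz's rate. Hence, any bound to the zero-error capacity that has sum-of-squares proofs of bounded degree already follows from the sphere-packing bound for a pure-state classical-quantum channel.
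\end{abstract}

\section{Introduction}
The zero-error capacity $C_0$ of a channel \cite{shannon-1956} is the rate of growth of the largest code whose words can never be confused. The basic general upper bound is Lov\'asz's inequality $C_0\leq\vartheta$ \cite{lovasz-1979}. It is not always tight \cite{haemers-1979}, but for many simple channels it has not been improved since 1979. For the cycle on seven symbols, for example, recent constructions give $e^{C_0}>3.2588$ \cite{buys-2026}, while the upper bound is still $e^\vartheta=3.3176\ldots$

Dalai \cite{dalai-ISIT,dalai-IT} identified Lov\'asz's bound as an instance of the sphere-packing bound for classical-quantum channels. This suggested replacing pure states with mixed ones, but Schrijver observed that nothing is gained in that way (see the final note of \cite{dalai-ISIT}). There is a much larger supply of candidate improvements. The theta function is only the first of a sequence of semidefinite programs, the sum-of-squares hierarchy \cite{lasserre-2002,laurent-2003}, whose level $k$ takes into account the interactions of up to $2k$ codewords. At a given block-length these programs do improve on $\vartheta$, and they eventually give the exact size of the best code. The question that matters for $C_0$ is whether some level improves the \emph{exponent}.

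In this paper, we answer this question for all channels and all levels: the exponent is always $\vartheta$. To our knowledge, this was not known even for Schrijver's variant of the theta function \cite{schrijver-1979}, which lies between the first two levels. The proof takes a sequence of sum-of-squares certificates of growing block-length and extracts from it the Gram matrix of a single-letter pure-state channel. As a consequence, the theta function is characterized as the smallest submultiplicative bound on the independence number that admits proofs of bounded degree.

\section{Bounds to the Zero-Error Capacity}

\subsection{Basic notations and definitions}
Let $G$ be a confusability graph on a finite alphabet $\X$. We write $u\simeq v$ if the symbols $u$ and $v$ are equal or adjacent. A coordinate $i$ \emph{separates} two words $x,y\in\X^N$ if $x_i\not\simeq y_i$, and the words are \emph{separated} if some coordinate separates them. A \emph{code} is a set of pairwise separated words, that is, an independent set in the strong power $G^N$. If $\alpha(G^N)$ is the largest size of a code, then $C_0=\lim_N\frac1N\log\alpha(G^N)$.

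As in \cite{dalai-ISIT}, the theta function is taken in logarithmic form,
\begin{equation}
\vartheta=\min_{\{u_x\},\psi}\ \max_{x\in\X}\ \log\frac{1}{\braket{u_x}{\psi}^2},
\label{eq:theta}
\end{equation}
where $\psi$ and the $u_x$ are real unit vectors and $\braket{u_x}{u_y}=0$ if $x\not\simeq y$. By \cite{dalai-ISIT}, $\vartheta$ is also the smallest rate $R_\infty$ at which the sphere-packing exponent becomes finite, among classical-quantum channels whose states are orthogonal for $x\not\simeq y$, and pure states attain the minimum.

The following inequality is the only property of $\vartheta$ needed for our lower bound.

\begin{lemma}
\label{lem:p}
Let $0<\gamma<1$. There is a function $p\geq0$ on $\X$ with $\sum_u p(u)=\gamma e^\vartheta$ such that
\begin{equation}
\sum_{u,v}p(u)p(v)Z(u,v)\leq\gamma\sum_u p(u)Z(u,u)
\label{eq:p}
\end{equation}
for every Hermitian positive semidefinite matrix $Z$ with $Z(u,v)=0$ whenever $u\not\simeq v$.
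\end{lemma}
\begin{IEEEproof}
By \cite[Th.~5]{lovasz-1979}, there are real unit vectors $d$ and $b_u$, with $b_u\perp b_v$ for adjacent $u\neq v$, such that $p_0(u)=\braket{d}{b_u}^2$ sums to $e^\vartheta$. If $Z$ is the Gram matrix of vectors $z_u$, the vectors $z_u\otimes b_u$ are mutually orthogonal. Contracting $\sum_u\braket{d}{b_u}z_u\otimes b_u$ with $d$ gives $\|\sum_up_0(u)z_u\|^2\leq\sum_up_0(u)\|z_u\|^2$. Take $p=\gamma p_0$.
\end{IEEEproof}

\subsection{Sum-of-squares bounds}
A \emph{certificate} of level $k$, length $N$ and value $M$ is a family of vectors $q_B$ in a real Euclidean space, indexed by the codes $B\subseteq\X^N$ with $|B|\leq k$, such that
\begin{equation}
M-|S|=\Bigl\|\sum_{B\subseteq S,\ |B|\leq k}q_B\Bigr\|^2\quad\text{for every code }S.
\label{eq:cert}
\end{equation}
In other words, $M-|S|$ is a sum of squares of polynomials of degree at most $k$ in the indicator vector of $S$. The infimum of the values is the level-$k$ Lasserre bound $\las_k(G^N)\geq\alpha(G^N)$; the usual definition by moment matrices is the dual program and has the same value. A certificate restricts to induced subgraphs. Hence $\las_k(G^N)$ is nondecreasing in $N$, and it does not increase if symbols are deleted.

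Lov\'asz's argument is a certificate of level one. Indeed, take tensor products $u_x$ and $\psi$ of the optimal vectors in \eqref{eq:theta}, and put $M=e^{N\vartheta}$ and $m_x=\sqrt M\braket{u_x}{\psi}$. With new orthonormal vectors $e_x$, the choice $q_\emptyset=\sqrt M\psi$ and $q_{\{x\}}=-m_xu_x+\sqrt{m_x^2-1}\,e_x$ satisfies \eqref{eq:cert}. Thus
\begin{equation}
\las_k(G^N)\leq e^{N\vartheta}.
\label{eq:upper}
\end{equation}
Our main result is that this is tight in the exponent.

\begin{theorem}
\label{th:main}
For every graph $G$ and every integer $k\geq1$,
\begin{equation}
\lim_{N\to\infty}\frac1N\log\las_k(G^N)=\vartheta .
\end{equation}
\end{theorem}

The closest earlier results concern the lowest levels. Ac\'in \emph{et al.} \cite{acin-2017} showed that Schrijver's variant is not multiplicative, so that it must be regularized before it bounds $C_0$. Polak \cite{polak-2019} computed bounds based on triples of codewords for small powers of odd cycles. Duan and Winter \cite{duan-winter-2016} obtained $\vartheta$ as the exact answer to a different relaxation, in which no-signalling correlations assist the communication. In the related problem of minimum distance, classical-quantum channels have recently given new bounds \cite{alrabiah-2026}, and the exponent of Delsarte's program has been determined \cite{salmon-2026}.

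Lower bounds for high levels of the hierarchy are known for random graphs \cite{barak-2019} and for graphs built from random constraint systems \cite{tulsiani-2009}. Mohanty, Raghavendra and Xu \cite{mohanty-2020} lift certain lower bounds from degree two to degree four. Theorem~\ref{th:main} may be seen as a lifting from degree two to every degree, valid for the powers of an arbitrary graph.

\begin{remark}
The difficulty beyond the first level is the following. Equation \eqref{eq:cert} prescribes the \emph{sum} of $\braket{q_B}{q_{B'}}$ over all ways of writing a code as $B\cup B'$, and these terms may cancel, whereas Lemma~\ref{lem:p} needs individual scalar products to vanish. We test the certificate against tensor powers and pass to a limit, which turns out to be finite dimensional. A reflection argument then removes the terms in which $B$ and $B'$ do not play symmetric roles, and an even power makes all remaining terms nonnegative. Reflection positivity is used in the spirit of \cite{freedman-2007}. The other tools are classical: moment sequences, symmetric polynomials and the Perron--Frobenius theorem for cones.
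\end{remark}

\section{Kernels and Reflections}

From now on we fix $k$, $\gamma$ and the function $p$ of Lemma~\ref{lem:p}, and we delete the symbols with $p(u)=0$. Put
\begin{equation*}
r=k^2,\qquad h=((2k)!)!\,.
\end{equation*}
The letter $C$ denotes constants that do not depend on the block-length.

\subsection{Basic notions}
We first normalize a certificate. Replacing $q_B$ with $N!^{-1/2}\bigoplus_\pi q_{\pi B}$, we make all scalar products invariant under permutations $\pi$ of the coordinates. We then add to each $q_{\{x\}}$ a new unit vector, orthogonal to everything else. The right hand side of \eqref{eq:cert} now equals $M$ for every $S$. Hence $\|q_\emptyset\|^2=M$, $\|q_{\{x\}}\|\geq1$ and, by M\"obius inversion,
\begin{equation}
\sum_{B\cup B'=S}\braket{q_B}{q_{B'}}=0\quad\text{for every code }S\neq\emptyset.
\label{eq:zero}
\end{equation}
For a tuple $x$ of words, let $q(x)$ be the vector indexed by the set of its entries if these are pairwise separated, and $q(x)=0$ otherwise.

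Let $A$ be a set of at most $2k$ elements, called \emph{points}. A \emph{configuration} $x$ of length $m$ assigns a word $x_a\in\X^m$ to each point. We view it as an array with columns $x^1,\ldots,x^m\in\X^A$, and say that two points are separated if their words are. A \emph{kernel} of degree $m$ is a complex function $P$ on these configurations, and $\one_x$ is the indicator of $x$. The product of kernels is their tensor product, so that degrees add. A kernel defines a polynomial in $z\in\mathbb{C}^{\X^A}$,
\begin{equation*}
P[z]=\sum_xP(x)\,z(x^1)\cdots z(x^m).
\end{equation*}
All our functionals will be invariant under permutations of the columns. We can thus regard kernels as the homogeneous elements of the commutative polynomial ring $\cR$ in the entries of $z$, and extend functionals by linearity.

Let $I$ and $L$ be disjoint sets with $|I|+|L|\leq k$. Let $L'=\{a':a\in L\}$ be a copy of $L$, and put $a'=a$ for $a\in I$. A kernel on $A=I\cup L\cup L'$ is \emph{positive} if, for every $x_I$, the matrix $P(x_I,x_L,x_{L'})$ with rows $x_L$ and columns $x_{L'}$ is Hermitian positive semidefinite. We write $\preceq$ for the resulting order. Products of positive kernels are positive, and $\pm P\preceq P'$ implies $\pm P^j\preceq P'^j$. A functional is \emph{positive} if it is nonnegative on the positive kernels in its domain.

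A \emph{split} of a set $A$ is an ordered partition $\sigma=(I,L,R)$ into possibly empty parts, with $|I\cup L|\leq k$ and $|I\cup R|\leq k$. For $P$ of degree $N$, put
\begin{equation*}
F_\sigma(P)=\sum_xP(x)\,\braket{q(x_{I\cup L})}{q(x_{I\cup R})}.
\end{equation*}
If $A\neq\emptyset$ and $P$ is supported on configurations in which all pairs of points are separated, then \eqref{eq:zero} gives
\begin{equation}
\sum_\sigma F_\sigma(P)=0.
\label{eq:splits}
\end{equation}
We abbreviate $F_{(I,L,L')}$ to $F_{I,L}$. This functional is positive.

Let $P_L$, $P$, $P_R$ be kernels of the same degree on $I\cup L\cup L'$, on $A$, and on $I\cup R\cup R'$. We call them a \emph{positive triple} if the block matrix $\left(\begin{smallmatrix}P_L&P\\P^*&P_R\end{smallmatrix}\right)$ is positive semidefinite for every $x_I$. The termwise product of two positive triples is a positive triple, since its block matrix is a principal submatrix of a tensor product. For a positive triple, the Cauchy--Schwarz inequality gives
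\begin{equation}
|F_\sigma(P)|^2\leq F_{I,L}(P_L)\,F_{I,R}(P_R).
\label{eq:CS}
\end{equation}

\subsection{Partition kernels}
For a partition $\cP$ of $A$, define a kernel of degree one by $\kappa_\cP(x)=\prod_{U\in\cP}p(x_U)$ if $x$ takes a constant value $x_U$ on each block $U$, and $\kappa_\cP(x)=0$ otherwise.

A \emph{marked partition} for $(I,L)$ is a partition of $I\cup L$ in which each block is declared \emph{shared} or \emph{private}, and all blocks that meet $I$ are shared. Its \emph{double} is the partition of $I\cup L\cup L'$ that has one block $U\cup U'$ for each shared $U$, and two blocks $U,U'$ for each private $U$. The kernel of a marked partition is that of its double. Let $\cF_{I,L}$ be the convex hull of these kernels. Shared singletons give an element $\Delta\in\cF_{I,L}$ whose matrices are diagonal and positive definite.

Given a partition $\cP$ of $A$ and a split $(I,L,R)$, declare a block shared if it meets $I$, or meets both $L$ and $R$. By restriction we obtain marked partitions $\cP_L$ for $(I,L)$ and $\cP_R$ for $(I,R)$. Then $(\kappa_{\cP_L},\kappa_\cP,\kappa_{\cP_R})$ is a positive triple, because each assignment of symbols to the shared blocks contributes a positive semidefinite block matrix of rank at most one. In particular, all elements of $\cF_{I,L}$ are positive.

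Fix a finite set $T$ so large that every element of every $\cF_{I,L}$ can be written as $\sum_{t\in T}w_t\kappa_{\cP_t}$ with a probability vector $w$. A \emph{coloring} of a set of points is a map $c$ from that set to $\X^r$, any two values of which are equal or separated. A \emph{diagram} on $A$ consists of a coloring and of partitions $(\cP_t)_{t\in T}$. A \emph{half} consists of a pair $(I,L)$, a coloring of $I\cup L$ and marked partitions $(\cP_t)_{t\in T}$. Up to renaming points, there are finitely many halves.

The double of a half is a diagram, with $c(a')=c(a)$. Conversely, a split of a diagram yields a left half and a right half. We call it a \emph{mirror split} if $R$ can be identified with $L'$ so that the diagram is the double of the left half.

\begin{lemma}
\label{lem:W}
There is a real function $W$ on diagrams, invariant under renaming points, with the following property. If a split of a diagram $\mathcal{D}$ is not a mirror split, then the double of one of its two halves has a larger value of $W$ than $\mathcal{D}$.
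\end{lemma}
\begin{IEEEproof}
Give each block of each $\cP_t$ an independent uniform tag in $\{1,\ldots,2k\}$. The label $\ell(a)$ of a point is its color together with the tags, indexed by $t$, of the blocks that contain it. Let $\theta_\ell$ be independent uniform variables on $[0,1]$, one for each possible label, and put $W(\mathcal{D})=\mathbb{E}\prod_{a\in A}\theta_{\ell(a)}$.

Given a split, condition on $\theta$ and on the tags of the shared blocks. Let $f_I$, $f_L$, $f_R$ be the conditional expectations of the products over $I$, $L$, $R$. Then $W(\mathcal{D})=\mathbb{E}f_If_Lf_R$, while the two doubles have values $\mathbb{E}f_If_L^2$ and $\mathbb{E}f_If_R^2$. Suppose that neither exceeds $W(\mathcal{D})$. Then $\mathbb{E}f_I(f_L-f_R)^2=0$, so $f_L=f_R$ as polynomials in $\theta$ for every choice of the shared tags.

For each $t$, give distinct tags to the shared blocks and to the private blocks in $L$. The resulting monomial of $f_L$ also occurs in $f_R$. Hence there are tags for the private blocks in $R$, and a bijection $a\mapsto a'$ from $L$ to $R$, with $\ell(a')=\ell(a)$. Each $\cP_t$ therefore has at least as many private blocks in $R$ as in $L$, and by symmetry equally many. So the private blocks in $R$ carry exactly the tags of those in $L$, one each. This means that the split is a mirror split.
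\end{IEEEproof}

\subsection{Exchangeable kernels}
Let $\mathcal{E}$ be the Euclidean space of families $\Omega=(\Omega^{(j)})_{j=0}^{2k}$, where $\Omega^{(j)}$ is a real symmetric function of $j$ words in $\X^h$. On any set $A$, the family defines a kernel of degree $h$, namely $\Omega^{(|A|)}$, which we also denote by $\Omega$.

For a tuple $x_I$ of at most $k$ words, consider the matrix $\Omega(x_I,y,y')$ indexed by multisets $y,y'$ of at most $k-|I|$ words. Let $\Omega^\circ(x)=\mathbb{E}\prod_a\theta_{x_a}$, with independent uniform variables $\theta_u\in[0,1]$, $u\in\X^h$. For $\Omega^\circ$ all these matrices are positive definite, because distinct monomials are linearly independent. We fix a sphere $\mathbb{S}\subset\mathcal{E}$ centered at $\Omega^\circ$, so small that they are positive definite for all $\Omega\in\mathbb{S}$.

Each $\Omega\in\mathbb{S}$ then gives a positive triple for every split. By compactness, for every $(I,L)$,
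\begin{equation}
\pm\Psi\preceq C\|\Psi\|\,\Omega\qquad(\Psi\in\mathcal{E},\ \Omega\in\mathbb{S}).
\label{eq:dom}
\end{equation}

\section{Limits of Certificates}
\label{sec:limits}

Put $H=\lfloor\sqrt n\rfloor$ and $N_n=n+r+hH$. Throughout this section we assume that, for some $\varepsilon>0$ and infinitely many $n$, there is a certificate of level $k$, length $N_n$ and value
\begin{equation}
M_n\leq e^{-\varepsilon n}(\gamma^2e^\vartheta)^n.
\label{eq:hyp}
\end{equation}
This will lead to a contradiction in Section~\ref{sec:final}.

\subsection{The limit functionals}
Let $A=I\cup L\cup L'$, $\Phi\in\cF_{I,L}$ and $\Omega\in\mathbb{S}$. For a kernel $P$ of degree $m$, define
\begin{equation}
E_n(P;\Phi,\Omega)=\gamma^{n|A|}F_{I,L}\bigl(P\,\Omega^H\Phi^{n+r-m}\bigr).
\end{equation}
A coloring $c$ of $I\cup L$, extended to $A$, is a configuration of length $r$, and $\one_c$ is a positive kernel. Let
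\begin{equation}
Q_n=\max E_n(\one_c;\Phi,\Omega),
\label{eq:Q}
\end{equation}
where the maximum is over all $(I,L)$, all \emph{injective} colorings $c$ of $I\cup L$, all $\Phi\in\cF_{I,L}$ and all $\Omega\in\mathbb{S}$. Taking $|I|=1$, $L=\emptyset$ and using $\|q_{\{x\}}\|\geq1$, we find
\begin{equation}
Q_n\geq e^{-CH}(\gamma^2e^\vartheta)^n.
\label{eq:Qlow}
\end{equation}

Let $\cJ\subseteq\cR$ be the ideal spanned by those $\one_x$ in which any two points of $I\cup L$ are separated, and so are any two points of $I\cup L'$. As the same condition is imposed on rows and on columns, $\cJ$ is spanned by its positive kernels.

\begin{lemma}
\label{lem:bound}
For each kernel $P\in\cJ$ there is a constant $C_P$ such that, for all $j\geq0$,
\begin{equation*}
\limsup_{n\to\infty}\ \max_{\Phi,\Phi',\Omega}\ \frac{|E_n(P\Phi'^j;\Phi,\Omega)|}{Q_n}\leq C_P\sqrt{j+1},
\end{equation*}
where $\Phi,\Phi'\in\cF_{I,L}$ and $\Omega\in\mathbb{S}$.
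\end{lemma}
\begin{IEEEproof}
We may assume that $P$ is positive. Multiplying $P$ by $\Phi^r$ does not change $E_n$, and $\Phi\preceq C\Delta$, so we may also assume that $P$ has degree $r+i$ with $i\geq0$. Now $P$ is dominated by a multiple of the sum of the diagonal kernels $\one_x\in\cJ$ of that degree. In each such $x$, a set of $r$ columns suffices to separate all pairs in $I\cup L$. After reordering columns, $\one_x\preceq C\one_c\Delta^i$ for an injective coloring $c$. It is thus enough to treat $P=\one_c\Delta^i$.

The kernel
$\Phi''=(1-\frac{j+1}n)\Phi+\frac jn\Phi'+\frac1n\Delta$
belongs to $\cF_{I,L}$, so $E_n(\one_c;\Phi'',\Omega)\leq Q_n$. Expand $\Phi''^n$. All terms contribute nonnegatively, and the coefficient of $\Delta^i\Phi'^j\Phi^{n-i-j}$ tends to $j^je^{-j-1}/(i!\,j!)$. Stirling's formula completes the proof.
\end{IEEEproof}

Write a maximizer in \eqref{eq:Q} as a half, a probability vector $w_n$ on $T$ and a family $\Omega_n$. Along a subsequence, the half is always the same half $\eta_0$, while $w_n\to w$ and $\Omega_n\to\Omega_\infty$. We use these same $w_n$ and $\Omega_n$ for \emph{every} half $\eta$. If $\eta$ has marked partitions $\cP_t$, put
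\begin{equation*}
\Phi_{\eta,n}=\sum_tw_{n,t}\,\kappa_{\cP_t},\qquad\Phi_\eta=\sum_tw_t\,\kappa_{\cP_t}.
\end{equation*}
By Lemma~\ref{lem:bound} and a diagonal argument, along a further subsequence the limit
\begin{equation}
\Pi_\eta(P)=\lim_nE_n(P;\Phi_{\eta,n},\Omega_n)/Q_n
\end{equation}
exists for all halves $\eta$ and all $P\in\cJ$. The functional $\Pi_\eta$ is positive and, for $P\in\cJ$ and $\Phi'\in\cF_{I,L}$, it satisfies
\begin{equation}
\Pi_\eta(P\Phi_\eta)=\Pi_\eta(P),\qquad\Pi_\eta(P\Phi'^j)=O(\sqrt j).
\label{eq:growth}
\end{equation}
For the half with no points, $\Pi_\eta=0$ by \eqref{eq:hyp} and \eqref{eq:Qlow}. Let $\mathcal{T}\subset\mathcal{E}$ be the linear hyperplane of directions tangent to $\mathbb{S}$ at $\Omega_\infty$.

\begin{lemma}
\label{lem:limit}
Every half $\eta$ has the following properties.
\begin{enumerate}
\item[(a)] $\Pi_\eta(P\Psi)=0$ for all $P\in\cJ$ and $\Psi\in\mathcal{T}$.
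\item[(b)] If $\Pi_\eta\neq0$, then each $a\in L$ lies in a private block of some $\cP_t$ with $w_t>0$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
(a) Choose $\Psi_n\to\Psi$ tangent to $\mathbb{S}$ at $\Omega_n$. For $P\in\cJ$ of degree $m$, and $j\leq H$, let
\begin{equation*}
b_{n,j}(P)=\frac{\gamma^{n|A|}}{Q_n}F_{I,L}\bigl(P\,\Psi_n^j\,\Omega_n^{H-j}\,\Phi_{\eta,n}^{n+r-m}\bigr).
\end{equation*}
Suppose first that $P$ is positive. By \eqref{eq:dom}, the kernels $C\Omega_n\pm\Psi_n$ are positive. Hence $|b_{n,j}|\leq C^jb_{n,0}$, and $b_{n,0}$ is bounded by Lemma~\ref{lem:bound}. Let $(b_j)$ be any subsequential limit. The functional $t^j\mapsto b_j$ is nonnegative on all products $(C+t)^i(C-t)^j$. By Hausdorff's moment theorem \cite[Ch.~VII]{feller}, $b_j=\int t^j\,d\nu$ for a positive measure $\nu$ on $[-C,C]$.

Fix a real $s$. The family $\Omega_n+\frac sH\Psi_n$ is within $O(H^{-2})$ of some $\Omega_n'\in\mathbb{S}$. So, for large $n$,
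\begin{equation*}
0\preceq\Omega_n+\tfrac sH\Psi_n\preceq\bigl(1+O(H^{-2})\bigr)\Omega_n'.
\end{equation*}
Taking $H$-th powers, Lemma~\ref{lem:bound} and dominated convergence give
\begin{equation*}
\int e^{st}\,d\nu=\lim_n\sum_j\binom Hj\Bigl(\frac sH\Bigr)^jb_{n,j}\leq C_P .
\end{equation*}
Since this holds for all real $s$, the measure $\nu$ is concentrated at $0$. Thus $b_{n,1}(P)\to0$, and by linearity this is true for every kernel $P\in\cJ$. As $\Omega_n$ is bounded, also $b_{n,1}(P\Omega_n)\to0$. The last quantity equals $E_n(P\Psi_n;\Phi_{\eta,n},\Omega_n)/Q_n$, which proves (a).

(b) Suppose that $a\in L$ lies in a shared block whenever $w_t>0$. Put $\hat I=I\cup\{a\}$ and $\hat L=L\setminus\{a\}$. We regard a kernel for $(\hat I,\hat L)$ as a kernel for $(I,L)$ supported on $x_a=x_{a'}$. This preserves products, positivity and the value of $F$.

The terms of $\Phi_{\eta,n}$ in which $a$ is private are dominated by $o(1)\Delta$. Hence $\Phi_{\eta,n}\preceq(1+o(1))\hat\Phi_n$ with $\hat\Phi_n\in\cF_{\hat I,\hat L}$. Let $\hat\Omega_n$ be the kernel that $\Omega_n$ defines for $(\hat I,\hat L)$. It is uniformly positive definite on functions of $x_L$ that are symmetric in $\hat L$, and these include the range of $\Omega_n$. Hence $\Omega_n\preceq C\hat\Omega_n$. Finally, a positive $P\in\cJ$ is dominated by a diagonal kernel $\hat P\in\cJ$. The double of $(\hat I,\hat L)$ has one point less than $A$, so
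\begin{equation*}
E_n(P;\Phi_{\eta,n},\Omega_n)\leq\gamma^ne^{o(n)}E_n(\hat P;\hat\Phi_n,\Omega_n).
\end{equation*}
By Lemma~\ref{lem:bound} for $(\hat I,\hat L)$, we get $\Pi_\eta(P)=0$.
\end{IEEEproof}

\subsection{Reduction to finite dimension}
Let $\eta$ be a half with coloring $c$. Let $\cK_D$ be the ideal spanned by those $\one_x$ in which any two points of the same color, both in $I\cup L$ or both in $I\cup L'$, are separated by at least $D$ columns. It is spanned by its positive kernels, and $\one_c\cK_1\subseteq\cJ$.

Let $\Gamma$ be the group of color-preserving permutations of $L$. For $\pi,\pi'\in\Gamma$, put $P^{\pi,\pi'}(x)=P(x_I,\pi x_L,\pi'x_{L'})$, and let $\bar P$ be the average of these kernels. Define
\begin{equation}
\Lambda_\eta(P)=\Pi_\eta(\one_c\bar P),\qquad P\in\cK_1 .
\end{equation}
If $P$ is positive, the convexity of its quadratic form gives $0\preceq\bar P\preceq|\Gamma|^{-1}\sum_\pi P^{\pi,\pi}$. Moreover, $\cF_{I,L}$ is invariant under $\Phi\mapsto\Phi^{\pi,\pi}$. Hence $\Lambda_\eta$ is positive and, by \eqref{eq:growth},
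\begin{equation}
\Lambda_\eta(P\Phi'^j)=O(\sqrt j)\qquad(P\in\cK_1,\ \Phi'\in\cF_{I,L}).
\label{eq:growth2}
\end{equation}
Let $\mathfrak{a}$ be the ideal generated by $\mathcal{T}$ and by
\begin{equation}
g_\eta=\prod_{\pi,\pi'\in\Gamma}\bigl(\Phi_\eta^{\pi,\pi'}-1\bigr).
\end{equation}
These generators are invariant under $\Gamma\times\Gamma$. By \eqref{eq:growth} and Lemma~\ref{lem:limit}(a), $\Lambda_\eta$ therefore vanishes on $\mathfrak{a}\cK_1$.

\begin{lemma}
\label{lem:finite}
There is $D\geq1$ such that the following holds for every half $\eta$. The functionals $P\mapsto\Lambda_\eta(fP)$ on $\cK_D$, with $f\in\cR$, form a finite dimensional space $\cW_\eta$, and no nonzero element of $\cW_\eta$ vanishes on $\cK_1\cK_D$.
\end{lemma}
\begin{IEEEproof}
We first show that $\mathfrak{a}$ has finitely many zeros. Among the real kernels of degree $h$ that are symmetric in the points of $A$, those coming from $\mathcal{T}$ have codimension at most one. So there is such a kernel $\Psi_0$ with the property that any other is congruent to a multiple of $\Psi_0$ modulo $\mathcal{T}$. Let $z$ be a common zero of $\mathcal{T}$, scaled so that $\Psi_0[z]\in\{0,1\}$. For $y\in\X^A$ and $1\leq j\leq|A|!$, the polynomial
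\begin{equation*}
\Bigl(\sum_{\pi}z(\pi y)^j\Bigr)^{h/j},
\end{equation*}
where $\pi$ runs over all permutations of $A$, is real, symmetric and of degree $h$. It can thus take only two values. By Newton's identities, $z(y)$ can take only finitely many values. Hence the zeros of $\mathcal{T}$ lie on finitely many lines through the origin. On each line $g_\eta$ has finitely many zeros, because $g_\eta[0]\neq0$.

By the Nullstellensatz, $\cR/\mathfrak{a}$ is finite dimensional, and hence so is $\cW_\eta$. Since $\cK_1$ is finitely generated, $\cK_1/\mathfrak{a}\cK_1$ is finite dimensional as well. The images of $\cK_1\supseteq\cK_2\supseteq\cdots$ in this quotient are therefore constant from some index $D$ on, and one $D$ serves for all halves. Finally, $\cK_{D+r}\subseteq\cK_1\cK_D$, as one sees by setting aside one separating column for each pair. An element of $\cW_\eta$ that vanishes on $\cK_1\cK_D$ thus vanishes on $\cK_{D+r}$, and hence on $\cK_D$.
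\end{IEEEproof}

We fix this $D$, and call a half \emph{live} if $\Lambda_\eta$ is nonzero on $\cK_D$. The half $\eta_0$ is live: its coloring is injective, so $\cK_D=\cR$, and $\Lambda_{\eta_0}(1)=1$. The half with no points is not live.

Choose a live half whose double $\mathcal{D}$ has the largest value of $W$. From now on, $A\neq\emptyset$ and $c$ are the point set and the coloring of $\mathcal{D}$. Let $\Sigma$ be the group of color-preserving permutations of $A$. Let $\cI_j$ be the ideal spanned by those $\one_x$ in which \emph{any} two points of $A$ of the same color are separated by at least $j$ columns. For each mirror split $\sigma$ of $\mathcal{D}$, we fix the identification of $R$ with $L'$ and denote the left half by $\eta(\sigma)$. The meaning of positivity, of $\Gamma$ and of $\cK_D$ depends on $\sigma$, but $\cI_D\subseteq\cK_D$ and $\Gamma\times\Gamma\subseteq\Sigma$ in all cases.

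\begin{lemma}
\label{lem:mirror}
For every $\Sigma$-invariant $P\in\cI_D$,
\begin{equation}
\sum_{\sigma\ \mathrm{mirror}}\Lambda_{\eta(\sigma)}(P)=0.
\label{eq:mirror}
\end{equation}
\end{lemma}
\begin{IEEEproof}
Let $P$ have degree $m$, and let $\Phi_n=\sum_tw_{n,t}\kappa_{\cP_t}$ for the partitions $\cP_t$ of $\mathcal{D}$. On the support of $\one_cP$ all pairs of points are separated. So, by \eqref{eq:splits},
\begin{equation*}
\sum_\sigma\frac{\gamma^{n|A|}}{Q_n}F_\sigma\bigl(\one_cP\,\Omega_n^H\Phi_n^{n+r-m}\bigr)=0.
\end{equation*}
For a mirror split we have $\bar P=P$, and the corresponding term tends to $\Lambda_{\eta(\sigma)}(P)$.

Let $\sigma=(I,L,R)$ be any other split, with halves $\eta_L$ and $\eta_R$. By Lemma~\ref{lem:W}, one of them is not live. The kernel $P$ is a linear combination of kernels $\one_y(x_I)u(x_L)v(x_R)\in\cI_D$, where $u$ and $v$ are indicators of orbits under the color-preserving permutations of $L$ and of $R$. Each of these is the middle term of a positive triple with outer terms $P_L=\one_y\,u\otimes u$ and $P_R=\one_y\,v\otimes v$. The outer terms equal their own averages and belong to the ideals $\cK_D$ of the respective halves. The factors $\one_c$, $\Omega_n$ and $\Phi_n$ also extend to positive triples, and $|A|$ is the mean of the sizes of the two doubles. By \eqref{eq:CS}, the squared modulus of the contribution of this kernel is, in the limit, at most $\Lambda_{\eta_L}(P_L)\Lambda_{\eta_R}(P_R)=0$.
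\end{IEEEproof}

\subsection{Excluding cancellations}
By the Perron--Frobenius theorem for cones \cite[Ch.~1]{berman}, a linear map that preserves a closed pointed convex cone $\mathcal{C}\neq\{0\}$ in a finite dimensional space has an eigenvector in $\mathcal{C}$, with a nonnegative eigenvalue. A commuting family of such maps has a \emph{common} eigenvector in $\mathcal{C}$. To see this, take an invariant subspace of least dimension that meets $\mathcal{C}\setminus\{0\}$. Each map has in this subspace an eigenspace that meets $\mathcal{C}\setminus\{0\}$. The eigenspace is again invariant, and so it is the whole subspace.

\begin{lemma}
\label{lem:vanish}
There are a mirror split $\sigma$ and a nonzero positive $\Lambda\in\cW_{\eta(\sigma)}$ such that
\begin{equation}
\Lambda(\Psi P)=0
\label{eq:vanish}
\end{equation}
for all $P\in\cK_D$ and all $\Sigma$-invariant $\Psi\in\cI_1$.
\end{lemma}
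\begin{IEEEproof}
Let $\mathcal{C}$ be the set of tuples $(\Lambda_\sigma)$, indexed by the mirror splits, with three properties: each $\Lambda_\sigma\in\cW_{\eta(\sigma)}$ is positive; $\Lambda_\sigma(\bar P)=\Lambda_\sigma(P)$ for all $P$; and $\sum_\sigma\Lambda_\sigma$ vanishes on the $\Sigma$-invariant elements of $\cI_D$. This is a closed convex cone of finite dimension. It is pointed because positive kernels span $\cK_D$. It is nonzero by Lemma~\ref{lem:mirror}, since the live half that defined $\mathcal{D}$ is one of the $\eta(\sigma)$.

Multiplication by a real $\Sigma$-invariant kernel that is positive for all mirror splits preserves $\mathcal{C}$. Let $(\Lambda_\sigma)\in\mathcal{C}$ be a common eigenvector of these maps. One such kernel of degree $m$ is
\begin{equation*}
\Xi_m(x)=\mathbb{E}\prod_{a\in A}\theta_{c(a),x_a},
\end{equation*}
where the $\theta$'s are independent and uniform on $[0,1]$. For each mirror split, its matrices are positive definite on the $\Gamma$-invariant functions of $x_L$, again because distinct monomials are independent. The matrices of any real $\Sigma$-invariant kernel $\Psi$ of degree $m$ are symmetric, with range in that space. So $\Xi_m\pm\delta\Psi$ are positive for small $\delta>0$. It follows that $\Psi$ acts on the eigenvector as a real scalar $\chi(\Psi)$, the same for all $\sigma$, and that $\delta|\chi(\Psi)|\leq\chi(\Xi_m)$.

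It suffices to show that $\chi(\Psi)=0$ when such a $\Psi$ lies in $\cI_1$. Suppose that $\mu=\chi(\Psi)\neq0$. Then $\chi(\Xi_m)>0$, and we put $\Xi=\Xi_m/\chi(\Xi_m)$. Fix a mirror split. For each $x_I$, consider the $\Gamma$-invariant functions of $x_L$ supported where all equally colored pairs in $I\cup L$ are separated. Let $K\in\cK_1$ be the kernel of degree $m$ given by the orthogonal projections onto these spaces, scaled so that $K\preceq\Xi$. Then $\pm\Psi\preceq CK$.

For positive $P\in\cK_D$ and all $i,j\geq0$,
\begin{equation*}
\Lambda_\sigma\bigl(PK^i(1-K)^j\bigr)=\Lambda_\sigma\bigl(PK^i(\Xi-K)^j\bigr)\geq0.
\end{equation*}
By Hausdorff's theorem, $\Lambda_\sigma(PK^i)=\int t^i\,d\nu_P$ for a unique positive measure $\nu_P$ on $[0,1]$. We extend $P\mapsto\nu_P$ by linearity. Take an even integer $e>D$. Comparing moments, and using $\pm\Psi^e\preceq C^eK^e$, we obtain
\begin{gather*}
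\nu_{K^e}=t\,\nu_{K^{e-1}},\qquad|\nu_{\Psi^e}|\leq C^e\nu_{K^e},\\
t^e\,\nu_{\Psi^e}=\mu^e\,\nu_{K^e}.
\end{gather*}
The first two relations show that $\nu_{\Psi^e}$ has no atom at $0$. The third then shows that it is a positive measure. Its mass is $\Lambda_\sigma(\Psi^e)$, and these masses sum to zero over $\sigma$, since $\Psi^e\in\cI_D$. Hence $\nu_{\Psi^e}=0$, and therefore $\Lambda_\sigma(K^e)=0$, for every $\sigma$.

Now let $P\in\cK_D$ be positive of degree $j$. Then $\bar P\preceq C\Xi_j$, and so
\begin{align*}
0\leq\mu^e\Lambda_\sigma(P)=\Lambda_\sigma(\bar P\Psi^e)&\leq C'\Lambda_\sigma(\Xi_jK^e)\\
&=C'\chi(\Xi_j)\Lambda_\sigma(K^e)=0.
\end{align*}
Thus all $\Lambda_\sigma$ vanish, which is impossible for an eigenvector.
\end{IEEEproof}

\section{Sums of Squares and the Lov\'asz Theta Function}
\label{sec:final}

We can now extract a single-letter Gram matrix and compare it with Lemma~\ref{lem:p}.

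\begin{IEEEproof}[Proof of Theorem~\ref{th:main}]
Assume \eqref{eq:hyp}. Let $\sigma$ be as in Lemma~\ref{lem:vanish}, and put $\eta=\eta(\sigma)$, so that $A=I\cup L\cup L'$. The positive elements of $\cW_\eta$ that satisfy \eqref{eq:vanish} form a nonzero closed pointed cone. It is preserved by multiplication by every positive kernel of degree one. Let $\Lambda$ be a common eigenvector. Since these kernels span all linear forms, there is $z\in\mathbb{C}^{\X^A}$ such that
\begin{equation*}
\Lambda(fP)=f[z]\,\Lambda(P)\qquad(f\in\cR,\ P\in\cK_D).
\end{equation*}
The eigenvalues are nonnegative, so the matrices $z(x_I,\cdot,\cdot)$ are Hermitian positive semidefinite. We prove two facts about $z$.

\emph{First, there is a point $a\in L$ such that}
\begin{equation}
z(y)=0\quad\text{whenever }y\in\X^A\text{ and }y_a\not\simeq y_{a'}.
\label{eq:fit}
\end{equation}
Say that $z$ separates two points if some column $y$ with $z(y)\neq0$ separates them. If $f\in\cI_1$ is a monomial, then $\sum_{\pi\in\Sigma}(\pi f)^j$ vanishes at $z$ for all $j\geq1$, by \eqref{eq:vanish}. Hence $f[z]=0$. So there is a pair of equally colored points of $A$ that $z$ does not separate. Otherwise, a product of one variable for each pair would be a monomial of $\cI_1$ that is nonzero at $z$.

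On the other hand, some monomial of $\cK_1$ is nonzero at $z$, by Lemma~\ref{lem:finite}. Thus any two equally colored points $b\neq d$ of $I\cup L$ are separated by a column $y$ with $z(y)\neq0$. By positive semidefiniteness, the diagonal entry $z(y_I,y_L,y_L)$ is nonzero too. This column separates each of $b,b'$ from each of $d,d'$. The unseparated pair must then be of the form $\{a,a'\}$ with $a\in L$, which proves \eqref{eq:fit}.

\emph{Second, $\kappa_\cP[z]\leq1$ for all marked partitions $\cP$, with equality for one in which $a$ is private.}
Indeed, \eqref{eq:growth2} holds for $\Lambda$, and so $\Phi'[z]\leq1$ for all $\Phi'\in\cF_{I,L}$. Since $g_\eta[z]=0$, we have $\Phi_\eta^{\pi,\pi'}[z]=1$ for some $\pi,\pi'\in\Gamma$. By the Cauchy--Schwarz inequality,
\begin{equation*}
1\leq\Phi_\eta^{\pi,\pi}[z]\,\Phi_\eta^{\pi',\pi'}[z].
\end{equation*}
Both factors lie in $[0,1]$, and therefore $\Phi_\eta^{\pi,\pi}[z]=1$. This number is the average, with weights $w_t$, of the values at $z$ of the kernels of the marked partitions of $\eta$, relabeled by $\pi$. So all the values with $w_t>0$ equal $1$. As $\Pi_\eta\neq0$, Lemma~\ref{lem:limit}(b) shows that $a$ lies in a private block $U$ of one of these relabeled partitions. Call it $\cP$.

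Let $Z(u,v)$ be the sum of $z(y)\prod_Vp(y_V)$ over the columns $y$ that are constant on the blocks of the double of $\cP$ and have $y_U=u$, $y_{U'}=v$. Here $V$ runs over the blocks other than $U$ and $U'$. The quadratic form of $Z$ at any vector is the value at $z$ of a positive kernel, so $Z$ is positive semidefinite. By \eqref{eq:fit}, $Z(u,v)=0$ if $u\not\simeq v$. Up to normalization, $Z$ is thus the Gram matrix of a pure-state channel compatible with $G$. If $\cP^*$ is obtained from $\cP$ by declaring $U$ shared, Lemma~\ref{lem:p} gives
\begin{align*}
1=\kappa_\cP[z]&=\sum_{u,v}p(u)p(v)Z(u,v)\\
&\leq\gamma\sum_up(u)Z(u,u)=\gamma\,\kappa_{\cP^*}[z]\leq\gamma .
\end{align*}
This contradicts $\gamma<1$.

Hence, for each $\varepsilon>0$, \eqref{eq:hyp} holds for only finitely many $n$. Since $N_n=n+O(\sqrt n)$ and $\las_k(G^N)$ is nondecreasing in $N$,
\begin{equation*}
\liminf_{N\to\infty}\frac1N\log\las_k(G^N)\geq\vartheta+2\log\gamma .
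\end{equation*}
Restoring the deleted symbols can only increase the left hand side. Letting $\gamma\to1$ and using \eqref{eq:upper} proves the theorem.
\end{IEEEproof}

Together with the result of \cite{dalai-ISIT} recalled after \eqref{eq:theta}, this describes exactly which converses have proofs of bounded degree.

\begin{corollary}
For a graph $G$ and a real number $\beta$, the following are equivalent.
\begin{enumerate}
\item For some $k$, there are certificates of level $k$, length $N$ and value at most $e^{N\beta+o(N)}$ for infinitely many $N$.
\item There is a pure-state classical-quantum channel, with orthogonal states for non-confusable symbols, that has $R_\infty\leq\beta$.
\end{enumerate}
\end{corollary}
\begin{IEEEproof}
Each statement is equivalent to $\vartheta\leq\beta$.
\end{IEEEproof}

\begin{corollary}
Let $f$ be a graph parameter that is submultiplicative under the strong product. If $f\geq\las_k$ for some $k$, then $f\geq e^\vartheta$. Thus $e^\vartheta$ is the least parameter with these two properties.
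\end{corollary}
\begin{IEEEproof}
We have $f(G)^N\geq f(G^N)\geq\las_k(G^N)$, and we let $N\to\infty$. The parameter $e^\vartheta$ is multiplicative \cite{lovasz-1979} and satisfies \eqref{eq:upper}.
\end{IEEEproof}

Theorem~\ref{th:main} also determines the regularization of every bound lying between some $\las_k$ and $e^\vartheta$. This includes Schrijver's variant, the bounds based on triples, and any fixed number of rounds of the semidefinite Lov\'asz--Schrijver procedure \cite{lovasz-schrijver-1991,laurent-2003}. None of them improves the bound $3.3176\ldots$ for the seven-cycle. For the graph of Haemers \cite{haemers-1979}, which has $C_0\leq\log7$ and $\vartheta=\log9$, every fixed level overestimates the size of the best code by a factor of at least $(9/7)^{N-o(N)}$. In this sense, rank arguments are not captured by sums of squares of bounded degree.

\begin{remark}
The proof uses compactness and gives no explicit rate of convergence. By a diagonal argument, the theorem remains true for a given graph if $k$ tends to infinity slowly enough with $N$. We leave open how fast $k$ must grow in order to go below $\vartheta$ when $C_0<\vartheta$. The theorem does not decide whether $C_0=\vartheta$ for any particular graph.
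\end{remark}

\end{document}
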